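\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\epsilon}

\title[Prescribed Multiplicity at $-\infty$]{Embedded Ancient Mean Curvature Flows with Prescribed Multiplicity of the Tangent Flow at $-\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by ancient space curves that emerge from multiply covered circles, we show that embedded hypersurfaces of dimension $n\geq 2$ can emerge from compact shrinkers with arbitrary multiplicity. Given a closed embedded shrinker $\Sigma\subset\R^{n+1}$ with an axis of symmetry and an integer $m\geq2$, we construct a smooth, closed, connected, embedded ancient mean curvature flow whose tangent flow at $-\infty$ is $\Sigma$ with multiplicity $m$. In particular, there are ancient flows of embedded two-spheres in $\R^3$ that emerge from the round sphere with any multiplicity.
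\end{abstract}

\maketitle

\section{Introduction}
A family of hypersurfaces $M_t^n\subset\R^{n+1}$ is a mean curvature flow if
\[
\partial_t x=-\vec H,
\]
where $\vec H=H\nn$ and $H=\operatorname{div}\nn$. The flow is \emph{ancient} if it exists for all sufficiently negative times. A \emph{shrinker} is a hypersurface $\Sigma$ with $\vec H=\frac{x^\perp}{2}$, so that $\sqrt{-t}\,\Sigma$ is a mean curvature flow. The entropy $\lambda(M)$ of \cite{CM-generic} is the supremum of the Gaussian area $(4\pi)^{-\frac n2}\int e^{-\frac{|x|^2}{4}}$ over the translates and dilates of $M$. If an ancient flow has bounded entropy, then by Huisken's monotonicity formula \cite{Hu} the hypersurfaces $\frac{M_t}{\sqrt{-t}}$ subconverge to a weak shrinker as $t\to-\infty$. This limit is called a \emph{tangent flow at $-\infty$}, and it may carry multiplicity.

The tangent flow at $-\infty$ can determine a great deal about a solution. If it is a round cylinder of multiplicity one, then the flow has codimension one \cite{CM-complexity}, and such flows have been classified (see \cite{CHH}, \cite{BL}). Stryker-Sun \cite{SS} proved codimension bounds and rigidity theorems for flows that converge rapidly to a compact shrinker. Their guiding examples are the torus curves of \cite{AAAW}, which include embedded space curves whose tangent flow at $-\infty$ is a circle of any given multiplicity.

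It is natural to suspect that this behavior needs higher codimension. For an embedded plane curve of finite entropy, a circle can only occur with multiplicity one \cite[Theorem 1.1]{CSSZ}. For $n\geq2$, the sphere $S^n$ has no nontrivial connected cover. Moreover, Bamler-Kleiner \cite{BK} proved that tangent flows at singularities of closed embedded surfaces in $\R^3$ have multiplicity one. In this paper, we show that every multiplicity nevertheless occurs at $-\infty$ for embedded hypersurfaces.

We say that a closed hypersurface $\Sigma\subset\R^{n+1}$ has an \emph{axis of symmetry} if it is invariant under a group $G\subset O(n+1)$ whose set of fixed points is a line that meets $\Sigma$. Round spheres have this property, and so do Angenent's shrinking tori \cite{An} in every dimension (take a line in the hyperplane of reflection). In $\R^3$, it suffices that $\Sigma$ be invariant under one nontrivial rotation whose axis meets $\Sigma$.

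Let $\mu$ be the largest eigenvalue of the stability operator
\[
L:=\Delta_\Sigma-\tfrac12\nabla_{x^T}+|A|^2+\tfrac12 .
\]
Testing with constants shows that $\mu>\frac12$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $\Sigma\subset\R^{n+1}$ be a closed connected embedded shrinker with an axis of symmetry. For every integer $m\geq2$ and every $\eta>0$, there is a smooth mean curvature flow $M_t\subset\R^{n+1}$, $t\in(-\infty,-1]$, with the following properties.
\begin{enumerate}
\item Each $M_t$ is closed, connected and embedded. It is a connected sum of $m$ copies of $\Sigma$.
\item As $t\to-\infty$, $\frac{M_t}{\sqrt{-t}}$ converges as a varifold to $\Sigma$ with multiplicity $m$. The convergence is smooth away from two points, and $\frac{M_t}{\sqrt{-t}}$ lies within distance $C(-t)^{-\mu+\eta}$ of $\Sigma$.
\item $\sup_t\lambda(M_t)=m\lambda(\Sigma)$.
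\end{enumerate}
\end{theorem}

The solution consists of $m$ sheets, with consecutive sheets joined by one small catenoidal neck. For the round sphere, $\mu=1$, and we obtain a hypersurface analog of the torus curves.

\begin{corollary}\label{cor:sphere}
For all $n,m\geq2$, there is an ancient flow of embedded $n$-spheres in $\R^{n+1}$ whose tangent flow at $-\infty$ is the round sphere with multiplicity $m$. Even without rescaling, the Hausdorff distance from $M_t$ to $S^n(\sqrt{-2nt})$ tends to zero as $t\to-\infty$.
\end{corollary}

For $n=m=2$, this is a nonconvex ancient flow of embedded two-spheres with entropy $\frac8e<3$. By contrast, embedded ancient plane curves with entropy less than $3$ are convex \cite{CSSZ}. Taking products with Euclidean spaces shows that multiplicity one cannot be dropped from the classification of asymptotically cylindrical flows, even for connected embedded solutions.

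\begin{corollary}\label{cor:cylinder}
For $2\leq k\leq n$ and $m\geq2$, there is a nonconvex, connected, properly embedded ancient flow in $\R^{n+1}$ whose tangent flow at $-\infty$ is $S^k(\sqrt{2k})\times\R^{n-k}$ with multiplicity $m$.
\end{corollary}

The symmetry in Theorem \ref{thm:main} serves to keep the necks from moving along $\Sigma$. We expect that it can be removed, but we do not prove this.

\subsection{Multiplicity in Mean Curvature Flow}
Ancient flows that emerge from a compact shrinker with multiplicity one can be built from its unstable directions (see \cite{ChMa}, \cite{BLM}, \cite{CCMS}). Hyperplanes with higher multiplicity occur at $-\infty$ for ancient pancakes (see \cite{Wa}, \cite{BLT}) and trombones \cite{AY}. We are not aware of an earlier published example of a connected embedded hypersurface flow with a compact tangent flow of higher multiplicity at $-\infty$. For the corresponding realization problem at a singular time, with multiplicity one, see \cite{CLSZ}.

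The closest work is that of Chen-Sun \cite{CS1}, \cite{CS2}. They constructed rotationally symmetric flows that converge to a minimal hypersurface with multiplicity two as $t\to+\infty$, by interpolating between necks that close and necks that open. We use the same dichotomy, but our shrinkers need not be rotationally symmetric, so we cannot reduce to a profile curve.

Bamler-Kleiner explain their proof in \cite{BK} by ruling out a doubled shrinking sphere with one catenoidal neck. Their point is that a small neck cannot stop the sheets from separating. Here, the same mechanism is what makes the sheets come together as $t\to-\infty$.

Joining nearby sheets by catenoids is the doubling construction of Kapouleas-Yang \cite{KY}, and Brendle-Kapouleas \cite{BrKa} used gluing to construct an ancient Ricci flow. The instability of the catenoid under the flow was exploited by Mramor-Payne \cite{MP}.

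\subsection{Strategy of the Proof}
We solve the rescaled flow starting from very thin stacks of $m$ copies of $\Sigma$, follow it until the stack has a definite thickness, and pass to a limit.

The main step is a regularity theorem for the necks (Proposition \ref{prop:neck}). It says that as long as one number $a_j$ stays small, the $j$th neck stays within $d^{3/2}$ of a catenoid at every parabolic scale $d$. The number $a_j$ measures the single unstable mode of the catenoid. The proof is a blowup argument in the spirit of the neck improvement theorem of Brendle-Choi \cite{BC}. The weight $d^{3/2}$ does not involve the size of the neck. As a result, we need neither an approximate solution nor the law governing the neck sizes, which would involve logarithms when $n=2$.

Next, since points have zero capacity in $\Sigma$, the gaps between the sheets grow at almost the rate $e^{\mu\tau}$ in rescaled time $\tau$. This growth keeps the necks from collapsing. It also dominates the common displacement of the sheets, provided that the flow continues to intersect $\Sigma$.

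This leaves $m$ ways for the construction to fail: one of the $m-1$ necks may open or close, or the flow may move to one side of $\Sigma$. We avoid all of them by a topological choice of $m$ parameters in the initial data, following the method of Wa\.zewski (compare \cite{Ve}).

\subsection{Organization of the Paper}
In \S2, we prove a Liouville theorem on the catenoid. In \S3, we define stacks and control their necks. In \S4, we estimate the separation of the sheets. In \S5, we prove Theorem \ref{thm:main}.

\section{The catenoid}
We write points of $\R^n\times\R$ as $(y,z)$ and set $\rho=|y|$. The catenoid is
\[
\cC=\{z=\pm f(\rho),\ \rho\geq1\},\qquad f(\rho)=\int_1^\rho(s^{2n-2}-1)^{-\frac12}\,ds .
\]
Let $\nn$ be the unit normal that points away from the axis along the waist $\{\rho=1\}$, and let $J=\Delta_\cC+|A|^2$. Vertical translation and dilation give the Jacobi fields
\[
Z_0=\langle\nn,e_{n+1}\rangle,\qquad Z_1=\langle\nn,(y,z)\rangle .
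\]
The catenoid has Morse index one (see \cite{FC} for $n=2$ and \cite{TZ} for $n\geq3$). Hence, the $L^2$ spectrum of $J$ consists of one simple eigenvalue $\omega>0$ and a subset of $(-\infty,0]$. The corresponding eigenfunction $\psi$ is positive, rotationally symmetric and even in $z$. Since $|A|\to0$ at infinity, $\psi$ and its derivatives decay exponentially. We normalize $\psi=1$ on the waist.

For $c=(\eps,\zeta)\in(0,\infty)\times\R$, let $\cC_c=\eps\,\cC+\zeta e_{n+1}$. Its two halves are the graphs of
\[
U_c^\pm(\rho)=\zeta\pm\eps f(\rho/\eps).
\]
We have $\partial_\eps U_c^\pm=\pm q(\rho/\eps)$, where $q(x)=f(x)-xf'(x)$. The function $q$ is increasing and eventually positive. Moreover, $xq'(x)$ is bounded for large $x$, and
\begin{equation}\label{eq:slow}
xq'(x)/q(x)\to0\quad\text{as }x\to\infty .
\end{equation}
Fix $R\geq2$ with $q(R)>0$ and $f'(R)\leq\frac1{10}$. For $\rho\geq R\max(\eps,\eps')$, we measure the distance between two catenoids at radius $\rho$ by
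\[
\cD_\rho(c,c'):=\max_\pm|U_c^\pm(\rho)-U_{c'}^\pm(\rho)|=|\zeta-\zeta'|+\Big|\int_\eps^{\eps'}q(\rho/e)\,de\Big| .
\]
By the properties of $q$, for $\rho'\geq\rho$ we have
\begin{equation}\label{eq:D}
C^{-1}|c-c'|\leq\cD_\rho(c,c')\leq\cD_{\rho'}(c,c')\leq C\Big(1+\log\frac{\rho'}{\rho}\Big)\cD_\rho(c,c').
\end{equation}

The next lemma classifies symmetric solutions of the linearized flow with subquadratic growth. The first step of its proof follows the idea that ancient caloric functions of polynomial growth are polynomials in time (see \cite{CM-caloric}).

\begin{lemma}\label{lem:liouville}
Let $G\subset O(n)$ be a group that fixes no nonzero vector, and let $I$ be $(-\infty,0]$ or $[-S,0]$. Suppose $V$ is a smooth $G$-invariant solution of $\partial_sV=JV$ on $\cC\times I$ with
\[
|V|\leq C(\rho+\sqrt{|s|})^{\frac32}.
\]
If $I=[-S,0]$, suppose also that $V(\cdot,-S)\in\operatorname{span}\{Z_0,Z_1,\psi\}$. Then there are constants $\alpha_0,\alpha_1,\alpha$ so that
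\[
V=\alpha_0Z_0+\alpha_1Z_1+\alpha e^{\omega s}\psi .
\]
\end{lemma}

\begin{proof}
If $I=[-S,0]$, the claim follows from uniqueness of solutions with polynomial growth. Suppose $I=(-\infty,0]$.

First, we remove the dependence on time. Fix $s_0\leq0$, let $\varrho$ be large, and let $\chi$ be a standard cutoff function that equals $1$ for $\rho\leq\varrho$ and $0$ for $\rho\geq2\varrho$. The function $E=(\partial_s-J)(\chi V)$ is supported where $\varrho\leq\rho\leq2\varrho$. At scale $\varrho$, this region is nearly flat and $|A|^2$ is small. Interior estimates therefore give
\[
\|\partial_s^iE\|_{L^2}\leq C_i\varrho^{\frac{n-1}{2}-2i}\quad\text{for }s_0-\varrho^2\leq s\leq s_0 .
\]
We also have $\|\chi V\|_{L^2}\leq C\varrho^{\frac{n+3}{2}}$ for these times. Let $\Pi$ be the orthogonal projection onto $\psi^\perp$, and set $F=\Pi(\chi V)$. Then $\partial_sF=JF+\Pi E$, so
\[
\partial_s^kF=J^kF+\sum_{i<k}J^{k-1-i}\Pi\,\partial_s^iE .
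\]
Since $J\leq0$ on $\psi^\perp$, we have $\|J^ie^{TJ}\Pi\|\leq C_iT^{-i}$ for $T>0$. Duhamel's formula for $\partial_s^kF$ on $[s_0-\varrho^2,s_0]$ now gives
\[
\|\partial_s^kF(s_0)\|_{L^2}\leq C_k\varrho^{\frac{n+3}{2}-2k}.
\]
For large $k$, this tends to zero as $\varrho\to\infty$, locally uniformly in $s_0$. Since $\psi$ decays exponentially, $\int V\psi$ is a constant multiple of $e^{\omega s}$, and $F$ converges locally to $W=V-\alpha e^{\omega s}\psi$ for some $\alpha$. Hence, $W$ is a polynomial in $s$. By the growth assumption, it is independent of $s$.

Second, we expand the Jacobi field $W$ in spherical harmonics of $y/|y|$. The part of degree $0$ solves a second order ODE, so it is a combination of $Z_0$ and $Z_1$. The part of degree $1$ vanishes by $G$-invariance. In degree $k\geq2$, solutions of the ODE behave like $\rho^k$ or $\rho^{2-n-k}$ on each end, and the growth assumption leaves only the second behavior. Horizontal translations give the positive solution $\rho^{1-n}$ of the ODE in degree $1$. The quotient of a coefficient of degree $k$ by this solution tends to zero at both ends. It satisfies the maximum principle, because the angular eigenvalue in degree $k$ exceeds that in degree $1$. Hence, it vanishes.
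\end{proof}

\section{Stacks and their necks}
Fix $\Sigma$, $G$ and $m$ as in Theorem \ref{thm:main}. From now until the last paragraph of \S5, $M_\tau$ denotes a solution of the rescaled flow
\[
\partial_\tau x=-\vec H+\tfrac12x^\perp .
\]
In this section, $C$ depends only on $\Sigma$ and $m$.

Let $\nu$ be the outward normal of $\Sigma$. We write points near $\Sigma$ as $p+w\nu(p)$ with $p\in\Sigma$. Graphs $w=u(p,\tau)$ solve a quasilinear parabolic equation whose linearization at $u=0$ is $\partial_\tau u=Lu$. Let $\phi>0$ satisfy $L\phi=\mu\phi$ and $\max\phi=1$. The \emph{thickness} of a closed hypersurface $M$ near $\Sigma$ is
\[
h(M):=\max_M\frac{|w|}{\phi}.
\]

The group $G$ preserves the region enclosed by $\Sigma$, so it fixes $\nu(P)$ at each point $P$ of $\Sigma$ on the axis. Hence, the axis crosses $\Sigma$ orthogonally, and $G$ fixes no nonzero vector of $T_P\Sigma$. Since $\Sigma$ is closed, there are at least two such points. We choose two of them, $P_0$ and $P_1$, and call them the \emph{poles}.

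At each pole $P$, we use Euclidean coordinates $(y,z)$ centered at $P$, with $z$ in the direction $\nu(P)$. Locally, $\Sigma$ is the graph of a function $u_\Sigma(y)=O(\rho^2)$. Let $B_\varrho(P)\subset\Sigma$ be the disk $\{\rho<\varrho\}$ in this graph. A graph $z=u(y,\tau)$ solves the rescaled flow if
\begin{equation}\label{eq:graph}
u_\tau=\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}+\frac12\big(\langle P,\nu(P)\rangle+u-y\cdot Du\big).
\end{equation}

\subsection{Stacks}
For $1\leq j\leq m-1$, let $Q_j=P_0$ if $j$ is even and $Q_j=P_1$ if $j$ is odd. Let $r>0$ be small, and let $0<h_0\leq r^4$.

\begin{definition}\label{def:stack}
A closed embedded $G$-invariant hypersurface $M$ with $h(M)\leq h_0$ is a \emph{stack} if it is the union of \emph{sheets} $S_1,\dots,S_m$ and \emph{necks} $N_1,\dots,N_{m-1}$ of the following form.
\begin{enumerate}[label=(S\arabic*)]
\item The sheet $S_k$ is a graph $w=u_k$ over $\Sigma$ minus the disks $B_{r/2}(Q_j)$ with $j\in\{k-1,k\}\cap\{1,\dots,m-1\}$. We have $|\nabla u_k|\leq1$, and $u_1<\dots<u_m$ where these are defined.
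\item In the coordinates at $Q_j$, the neck $N_j$ is the normal graph of a function $v_j$ over $\cC_{c_j}\cap\{\rho\leq r\}$, where $c_j=(\eps_j,\zeta_j)$, $\eps_j\leq r^2$, and
\[
\|v_j\|:=\sup\big(\rho^{-\frac32}|v_j|+\rho^{-\frac12}|\nabla v_j|+\rho^{\frac12}|\nabla^2v_j|\big)\leq1 .
\]
Its lower end continues $S_j$, and its upper end continues $S_{j+1}$. The pieces meet only in these overlaps.
\item At the point $X_j=(\eps_je_1,\zeta_j)$, both $v_j$ and its derivative along the meridian vanish.
\end{enumerate}
\end{definition}

A stack is a connected sum of $m$ copies of $\Sigma$. Condition (S3) says that $X_j$ is the point closest to the axis on the meridian curve $N_j\cap\{y=\rho e_1\}$. By (S2), this minimum is unique and nondegenerate. Hence, $c_j$ is determined by $M$ and varies smoothly with $M$. We define
\[
a_j:=-\eps_j^{1/2}H(X_j),
\]
where $H$ is taken with respect to the normal pointing away from the axis.

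The part of $N_j$ with $\rho\leq3\eps_j$ has height comparable to $\eps_j$, and it lies in $\{|z|\leq C(h(M)+\eps_j^2)\}$. Therefore
\begin{equation}\label{eq:epsh}
\eps_j+|\zeta_j|\leq Ch(M).
\end{equation}
Over $2R\eps_j\leq\rho\leq\frac34r$, the ends of $N_j$ are graphs $z=u^\pm(y)$ with
\begin{equation}\label{eq:ends}
|u^\pm-U_{c_j}^\pm|\leq C\rho^{\frac32},\qquad|Du^\pm|+\rho|D^2u^\pm|\leq C\Big(\frac{\eps_j}{\rho}+\rho^{\frac12}\Big).
\end{equation}
We use the ends to extend the functions $u_k$ toward the poles.

\begin{definition}
A rescaled flow $M_\tau$, $0\leq\tau\leq T$, is \emph{controlled} if each $M_\tau$ is a stack and, for all $j$ and $0\leq\tau'\leq\tau\leq T$,
\begin{equation}\label{eq:history}
\cD_d\big(c_j(\tau),c_j(\tau')\big)\leq d^{\frac32},\quad\text{where }d=R\max\big(\eps_j(\tau),\eps_j(\tau')\big)+\sqrt{\tau-\tau'} .
\end{equation}
\end{definition}

We write $h(\tau)=h(M_\tau)$. By \eqref{eq:D}, a controlled flow satisfies
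\begin{equation}\label{eq:epspast}
\eps_j(\tau')\leq2\eps_j(\tau)+C(\tau-\tau')^{\frac34}\quad\text{for }\tau'\leq\tau .
\end{equation}

\subsection{Initial data}
Let $\kappa>0$ be a small dimensional constant, to be fixed in Proposition \ref{prop:neck}. Given a small $\eps_0>0$ and parameters $(\alpha_1,\dots,\alpha_{m-1},b)\in[-1,1]^m$, we build an initial hypersurface as follows. Set $\Lambda=\eps_0f(\eps_0^{-1/2})$, and start with the $m$ parallel hypersurfaces
\[
w=w_k:=(2k-m-1+mb)\Lambda,\qquad k=1,\dots,m .
\]
Near $Q_j$, use the coordinates $(y,w)$, where $y$ is the coordinate of the base point $p\in\Sigma$. Let $c_j^\circ=(\eps_0,w_j+\Lambda)$. In these coordinates, $\cC_{c_j^\circ}$ meets the levels $w_j$ and $w_{j+1}$ at $\rho=\sqrt{\eps_0}$. Use it to join those two levels, interpolating with a radial cutoff function over $\sqrt{\eps_0}\leq\rho\leq2\sqrt{\eps_0}$. Finally, displace this catenoid normally by
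\[
\frac{2\kappa\alpha_j}{\omega}\,\eps_0^{3/2}\,\psi_j,
\]
cut off radially before $\rho=\sqrt{\eps_0}$. Here $\psi_j$ is $\psi$ transplanted to $\cC_{c_j^\circ}$. For small $\eps_0$, the result is embedded and $G$-invariant, and it depends continuously on the parameters.

The coordinates $(y,w)$ differ from the Euclidean coordinates by $O(\rho^2+|w|\rho)$, and $|w|\leq C\eps_0|\log\eps_0|$. The interpolation changes heights by $O(\rho^2)$. Hence, in Euclidean coordinates, the $j$th neck is the normal graph over $\cC_{c_j^\circ}$ of
\begin{equation}\label{eq:initial}
\frac{2\kappa\alpha_j}{\omega}\,\eps_0^{3/2}\,\psi_j+e_j,\qquad|\nabla^ie_j|\leq C_i\rho^{\frac74-i}\quad(i\geq0).
\end{equation}
It follows that $|c_j-c_j^\circ|\leq C(\kappa+\eps_0^{1/4})\eps_0^{3/2}$ and $\|v_j\|\leq C(\kappa+r^{1/4})$. Thus, for small $\kappa$, $r$ and $\eps_0$, the initial hypersurface is a stack. Since $-H$ linearizes to $J$, we also have
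\begin{equation}\label{eq:initiala}
a_j=2\kappa\alpha_j+O(\eps_0^{1/4}).
\end{equation}

All flows below start from one of these hypersurfaces, and so they are $G$-invariant. The initial functions $u_k$ are constant where $\rho\geq2\sqrt{\eps_0}$. Hence, the interior estimates for graphs with bounded slope (see \cite{EH}) hold there up to $\tau=0$. For a controlled flow and $C\sqrt{h_0}\leq\varrho\leq r$, they give
\begin{equation}\label{eq:outer}
|\nabla^iu_k|\leq C_ih_0\varrho^{-i}\quad\text{outside }B_\varrho(P_0)\cup B_\varrho(P_1).
\end{equation}
At a pole where $S_k$ has no neck, the disk need not be removed. In particular, the slope bound in (S1) improves to $Cr^3$.

\subsection{Neck improvement}
We now improve the remaining bounds.

\begin{proposition}\label{prop:neck}
There are $\kappa>0$ and $r_*>0$ so that the following holds for $r\leq r_*$ and $h_0\leq r^4$. Suppose $M_\tau$ is controlled on $[0,T]$ and $|a_j|\leq3\kappa$ on $[0,T]$. Then, at $\tau=T$,
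\begin{enumerate}[label=(\alph*)]
\item $\|v_j\|\leq\frac12$,
\item \eqref{eq:history} holds with $\frac12d^{3/2}$ on the right, for all $\tau'\leq T$,
\item $\big|\eps_j^2\frac{d}{d\tau}a_j-\omega a_j\big|\leq\frac12\omega\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $\kappa$ in Case 1 below. Suppose that one of the conclusions fails for a sequence of flows with $r\to0$. We drop the index of the sequence and the index $j$, and we pass to subsequences freely. Write $c=(\eps,\zeta)$ for $c(T)$.

Let $\ell\geq\eps$ be the scale of the failure. For (a), it is the value of $\rho$ at a point where the bound fails. For (b), it is the value of $d$. For (c), it is $\eps$.

We first show that $\ell/r\to0$. By \eqref{eq:epsh}, for $\rho\geq R\eps$ we have
\[
|U_c^\pm(\rho)|\leq Ch_0+C\sqrt{\eps\rho}\leq Cr^4+Cr^2\sqrt\rho,
\]
and the same holds for $c(\tau')$. Hence, (b) cannot fail if $d/r$ is bounded below. Where $\rho$ is comparable to $r$, the bounds \eqref{eq:outer} and $u_\Sigma=O(\rho^2)$ give $|\nabla^iv|=O(r^{2-i})$, so (a) cannot fail there. Finally, $\eps\leq Cr^4$.

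Next, we compare the past of the flow with the single catenoid $\cC_c$. Combining \eqref{eq:D}, \eqref{eq:ends} and \eqref{eq:history}, we obtain
\begin{equation}\label{eq:frozen}
|u^\pm(y,\tau)-U_c^\pm(\rho)|\leq C\big(\rho+\sqrt{T-\tau}\big)^{\frac32}
\end{equation}
for $2R\max(\eps,\eps(\tau))\leq\rho\leq\frac34r$.

\emph{Case 1: $\ell/\eps$ is bounded.} Translate by $-\zeta e_{n+1}$, dilate by $\eps^{-1}$, and use the time $s=(\tau-T)/\eps^2$. For bounded $s$, \eqref{eq:D} and \eqref{eq:history} give
\begin{equation}\label{eq:cdrift}
|c(\tau)-c|\leq C\eps^{\frac32}(1+|s|)^{\frac34}.
\end{equation}
Thus, on compact sets, the dilated necks are normal graphs over $\cC$ of functions $\eps^{1/2}\tilde V$, with $\tilde V$ bounded in $C^2$. They move by mean curvature plus a velocity of size $O(\eps)$. By parabolic estimates, which hold up to the initial time by \eqref{eq:initial}, the functions $\tilde V$ converge smoothly to a $G$-invariant solution of $\partial_sV=JV$. It is defined for $s\in(-\infty,0]$ or $s\in[-S,0]$, where $S=\lim T/\eps^2$. If $S=0$, its time derivatives are those given by the equation.

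By (S2), \eqref{eq:frozen} and \eqref{eq:cdrift}, we have $|V|\leq C(\rho+\sqrt{|s|})^{3/2}$. If $S<\infty$, then $V(\cdot,-S)\in\operatorname{span}\{Z_0,Z_1,\psi\}$ by \eqref{eq:initial} and \eqref{eq:cdrift}. So Lemma \ref{lem:liouville} applies. At the waist, $Z_1=\psi=1$ and $Z_0=0$, while only $Z_0$ has nonzero derivative along the meridian. Hence, (S3) at time $T$ gives
\[
V=\alpha(e^{\omega s}\psi-Z_1).
\]
The waist point depends smoothly on the hypersurface, so
\[
a\to\omega\alpha e^{\omega s}\ \text{ in }C^1,\qquad\eps^{-\frac32}\big(c(\tau)-c\big)\to\big(\alpha(e^{\omega s}-1),0\big).
\]
The first limit shows that (c) holds far along the sequence, and that $|\alpha|\leq3\kappa/\omega$. The functions $Z_1$ and $q$ grow at most logarithmically. Therefore, the limit of the quantity in (a), and the limit of $d^{-3/2}\cD_d$ in (b), are at most $C(n)\kappa$. We fix $\kappa$ so that $C(n)\kappa\leq\frac14$, and so that the initial hypersurfaces are stacks. This is a contradiction.

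\emph{Case 2: $\ell/\eps\to\infty$.} Set
\[
\tilde V^\pm(y,s)=\ell^{-\frac32}\big(u^\pm(\ell y,T+\ell^2s)-U_c^\pm(\ell|y|)\big).
\]
By \eqref{eq:epspast}, $\eps(\tau)/\ell\to0$ uniformly for bounded $s$. So these functions are eventually defined on compact subsets of $\{y\neq0\}$. On such sets, $u^\pm$ and $U_c^\pm$ have slopes and rescaled second derivatives that tend to zero. Subtracting the minimal surface equation for $U_c^\pm$ from \eqref{eq:graph}, we see that $\tilde V^\pm$ solves a linear equation whose coefficients converge to those of the heat equation, with an inhomogeneous term $O(\ell^{1/2})$.

Hence, $\tilde V^\pm$ converges smoothly away from $\{y=0\}$ to a $G$-invariant solution $V^\pm$ of the heat equation. By \eqref{eq:frozen},
\begin{equation}\label{eq:Vgrowth}
|V^\pm|\leq C(|y|+\sqrt{|s|})^{\frac32}.
\end{equation}
Since $V^\pm$ is locally bounded and $n\geq2$, it extends smoothly across $\{y=0\}$.

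We claim that $V^\pm$ is constant. If it is ancient, then \eqref{eq:Vgrowth} shows that it is an affine function of $y$, and $G$-invariance removes the linear part. Otherwise, by \eqref{eq:initial}, its initial value is the limit of $\ell^{-3/2}(U_{c^\circ}^\pm-U_c^\pm)(\ell|y|)$. By \eqref{eq:slow}, we have
\[
\rho\,|\partial_\rho(U_{c^\circ}^\pm-U_c^\pm)|=o\big(\cD_\rho(c^\circ,c)\big)
\]
for $\rho$ comparable to $\ell$. So the initial value is constant, and the claim follows by uniqueness. Now \eqref{eq:Vgrowth} at $(0,0)$ gives $V^\pm\equiv0$.

Smooth convergence near $|y|=1$, $s=0$ shows that (a) cannot fail. Suppose (b) fails for a time $\tau'$, so that $d=\ell$ and $T-\tau'\leq\ell^2$. Fix a small $\theta>0$. At time $\tau'$ and radius $\theta\ell$, we have $|u^\pm-U_c^\pm|=o(\ell^{3/2})$. By \eqref{eq:ends}, we also have $|u^\pm-U_{c(\tau')}^\pm|\leq C(\theta\ell)^{3/2}$ there. Hence, \eqref{eq:D} gives
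\[
\cD_\ell(c,c(\tau'))\leq C(1+|\log\theta|)\big(\theta^{\frac32}+o(1)\big)\ell^{\frac32}.
\]
For small $\theta$, this is eventually less than $\frac12\ell^{3/2}$, which is a contradiction.
\end{proof}

\section{Separation of the sheets}
We fix the remaining constants in the following order. Let $\theta$ be the dimensional constant chosen in the proof of Lemma \ref{lem:necksize}. Fix $r\leq r_*$ small, depending only on $\Sigma$ and $m$.

The eigenvalue $\mu$ is simple. Let $\mu_2<\mu$ be the next eigenvalue of $L$. A solution of $\partial_sV=LV$ with $|V|\leq2e^{\mu s}\phi$ for small $s>0$ differs from a multiple of $e^{\mu s}\phi$ by at most $Ce^{\mu_2s}\phi$ for $s\geq1$. Hence, there is a $T_1\geq2$, depending only on $\Sigma$, so that every such solution satisfies
\begin{equation}\label{eq:T1}
V(\cdot,T_1)\text{ has a zero}\quad\Longrightarrow\quad|V(\cdot,T_1)|\leq\tfrac18e^{\mu T_1}\phi .
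\end{equation}
Decrease $\eta$ so that $\eta\leq\frac14$ and $e^{\eta T_1}\leq2$.

Points have zero capacity in $\Sigma$. So we can choose $r_1\leq\frac18\theta^2r$ for which the largest Dirichlet eigenvalue of $L$ on
\[
\Sigma_1:=\Sigma\setminus\big(B_{r_1}(P_0)\cup B_{r_1}(P_1)\big)
\]
exceeds $\mu-\eta$. Let $\phi_1>0$ be the eigenfunction, and set $\xi=\phi_1+\delta\phi_1^2$. We have $L(\phi_1^2)=2|\nabla\phi_1|^2+O(\phi_1^2)$, and $\nabla\phi_1\neq0$ on $\partial\Sigma_1$. Hence, for small $\delta>0$,
\begin{equation}\label{eq:xi}
L\xi>(\mu-\eta)\xi\quad\text{on all of }\Sigma_1,\text{ including its boundary.}
\end{equation}

Finally, we take $h_0$ small depending on all of these choices. From now on, $C$ may depend on $r$, $r_1$ and $\eta$, but not on $\eps_0$ or on the parameters.

\subsection{Upper and lower growth bounds}

\begin{lemma}\label{lem:compare}
Let $V$ be a smooth solution of $\partial_sV=LV$ on $\Sigma\times[0,T_1]$, and let $\delta>0$. For all sufficiently small $\gamma>0$, any closed rescaled flow near $\Sigma$ with $M_\tau\subset\{w\leq\gamma V(\cdot,0)\}$ satisfies
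\[
M_{\tau+s}\subset\{w\leq\gamma(V(\cdot,s)+\delta\phi)\}\quad\text{for }0\leq s\leq T_1 .
\]
The analogous lower bound also holds. In particular, a controlled flow satisfies
\begin{equation}\label{eq:hgrowth}
h(\tau+s)\leq2e^{\mu s}h(\tau)\quad\text{for }0\leq s\leq T_1 .
\end{equation}
\end{lemma}

\begin{proof}
The nonlinear terms in the equation for the graph of $\gamma\big(V+\delta e^{(\mu+1)(s-T_1)}\phi\big)$ are $O(\gamma^2)$. So this graph is a strict supersolution for small $\gamma$, and we apply the avoidance principle. For \eqref{eq:hgrowth}, take $V=\pm e^{\mu s}\phi$ and $\delta=1$.
\end{proof}

We measure the gaps of a stack by
\[
g_j:=\inf_{\Sigma_1}\frac{u_{j+1}-u_j}{\xi},\qquad g:=\inf_{\Sigma_1}\frac{u_m-u_1}{\xi}.
\]
Note that $g\leq Ch$. The initial hypersurfaces satisfy $g_j\geq C^{-1}\Lambda\geq C^{-1}\eps_0$ and $h\leq C\Lambda\leq Cg$.

\begin{lemma}\label{lem:gap}
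Along a controlled flow, $e^{-(\mu-\eta)\tau}g_j(\tau)$ and $e^{-(\mu-\eta)\tau}g(\tau)$ are nondecreasing.
\end{lemma}

\begin{proof}
By \eqref{eq:outer}, the difference of two sheets is a positive solution on $\Sigma_1$ of a linear equation whose coefficients are within $Ch_0$ of those of $\partial_\tau-L$. By \eqref{eq:xi}, $e^{(\mu-\eta)\tau}\xi$ is a subsolution of this equation when $h_0$ is small. It vanishes on $\partial\Sigma_1$, so the maximum principle applies.
\end{proof}

Next, we show that a gap between two sheets holds their neck open.

\begin{lemma}\label{lem:necksize}
Along a controlled flow, $\eps_j(\tau)\geq C^{-1}\eps_0^2$. For $\tau\geq1$, we also have
\[
\eps_j(\tau)\geq C^{-1}g_j(\tau-1)^2 .
\]
\end{lemma}

\begin{proof}
Fix $\tau_1$, and set $\eps=\eps_j(\tau_1)$ and $\tau_0=\max(0,\tau_1-r^2/16)$. Define
\[
\Psi=\rho^{\frac12}-\theta P^{\frac12},\qquad P=(\rho^2+\tau_1-\tau+K^2\eps^2)^{\frac12},
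\]
and let $\Omega=\{\Psi>0,\ \rho<r/2,\ \tau_0<\tau\leq\tau_1\}$. On $\Omega$, we have $\rho>\theta^2P$, so \eqref{eq:epspast} gives
\[
\eps_j(\tau)/\rho\leq\theta^{-2}\big(2K^{-1}+C(\Sigma,m)r^{\frac12}\big).
\]
Given $\theta$, this is as small as we like when $K$ is large and $r$ is small. Then both ends of the neck are graphs over $\Omega$. By \eqref{eq:graph} and \eqref{eq:ends}, $\sigma=u^+-u^->0$ solves
\[
\sigma_\tau=\mathsf a^{ik}\sigma_{ik}+\mathsf b\cdot D\sigma+\tfrac12\sigma,
\]
where $|\mathsf a^{ik}-\delta^{ik}|+\rho|\mathsf b|$ is as small as we like.

We have $\Delta\rho^{1/2}\geq\frac14\rho^{-3/2}$, since $n\geq2$. We also have
\[
|\partial_\tau P^{\frac12}|+|D^2P^{\frac12}|+\rho^{-1}|DP^{\frac12}|\leq C(n)\rho^{-\frac32}.
\]
Hence, $\Psi$ is a subsolution in $\Omega$ if we first take $\theta\leq\frac14$ small, then $K$ large and $r$ small.

Consider the part of the parabolic boundary of $\Omega$ where $\Psi>0$. If $\tau_0>0$, it lies in the annulus $\frac14\theta^2r\leq\rho\leq\frac12r$. By Lemma \ref{lem:gap} and the choice of $r_1$, we have $\sigma\geq\gamma:=C^{-1}g_j(\tau_0)$ there. If $\tau_0=0$, the same lemma and the form of the initial data give $\sigma\geq\gamma:=C^{-1}\eps_0$ there. Since $\Psi\leq1$, the maximum principle gives $\sigma\geq\gamma\Psi$ in $\Omega$.

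At $\tau=\tau_1$ and $\rho=K\eps$, we have $\Psi\geq\frac12\sqrt{K\eps}$, while $\sigma\leq C\eps$ by \eqref{eq:ends}. Hence, $\eps\geq C^{-1}\gamma^2$. Both claims now follow from Lemma \ref{lem:gap}.
\end{proof}

\subsection{The gap controls the thickness}
The sheets could drift away from $\Sigma$ together while remaining much closer to each other. The next lemma rules this out for flows that intersect $\Sigma$.

\begin{lemma}\label{lem:ratio}
If $M_\tau$ is controlled and intersects $\Sigma$ for all $\tau\in[0,T]$, then $h\leq Cg$ on $[0,T]$.
\end{lemma}

\begin{proof}
We claim that for large $K_1$ and small $h_0$,
\begin{equation}\label{eq:dichotomy}
h(\tau+T_1)\leq\max\big\{\tfrac14e^{\mu T_1}h(\tau),\ K_1g(\tau+T_1)\big\}
\end{equation}
whenever $0\leq\tau\leq T-T_1$. Assuming this, Lemma \ref{lem:gap} and $e^{\eta T_1}\leq2$ give
\[
\frac hg(\tau+T_1)\leq\max\Big\{\frac12\,\frac hg(\tau),\ K_1\Big\}.
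\]
By \eqref{eq:hgrowth} and Lemma \ref{lem:gap}, $h/g$ increases by at most a factor of $4$ on any interval of length at most $T_1$. Since $h\leq Cg$ initially, the lemma follows.

Suppose \eqref{eq:dichotomy} fails along a sequence with $K_1\to\infty$ and $h_0\to0$. Set $\gamma=h(\tau)$. By \eqref{eq:epsh}, the necks shrink to the poles. By \eqref{eq:hgrowth} and interior estimates, the functions $\gamma^{-1}u_k(\cdot,\tau+s)$ subconverge smoothly on $(\Sigma\setminus\{P_0,P_1\})\times(0,T_1]$. The limits $V_1\leq\dots\leq V_m$ solve $\partial_sV_k=LV_k$ and satisfy $|V_k|\leq2e^{\mu s}\phi$, so they extend across the poles.

Since $g(\tau+T_1)/\gamma\to0$, the functions $V_1$ and $V_m$ agree at some point at time $T_1$. By the strong maximum principle, all the $V_k$ equal one function $V$.

We now pass from convergence away from the poles to a bound on all of $M_{\tau+T_1}$. Given $\delta>0$, choose a smooth function $W\geq V(\cdot,1)+\delta$ that equals $V(\cdot,1)+\delta$ outside small disks around the poles and exceeds $2e^\mu$ on smaller disks. We can do so with $W$ bounded independently of the size of the disks. Far along the sequence, $M_{\tau+1}\subset\{w\leq\gamma W\}$. If the disks are small enough, the solution of the linear equation with value $W$ at time $1$ is at most $V+C\delta$ at time $T_1$. Applying Lemma \ref{lem:compare}, and arguing in the same way from below, we obtain
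\[
M_{\tau+T_1}\subset\{|w-\gamma V(\cdot,T_1)|\leq o(\gamma)\}.
\]
This hypersurface intersects $\Sigma$, so $V(\cdot,T_1)$ has a zero. By \eqref{eq:T1}, $h(\tau+T_1)\leq(\frac18+o(1))e^{\mu T_1}\gamma$. This contradicts the failure of \eqref{eq:dichotomy}.
\end{proof}

\section{Construction of the ancient flow}

\subsection{Choice of the parameters}
Set $h_1=h_0/(4e^\mu)$.

\begin{proposition}\label{prop:shoot}
For every sufficiently small $\eps_0$, there are parameters in $[-1,1]^m$ and a time $T$ so that the flow is controlled on $[0,T]$, intersects $\Sigma$ at each time in $[0,T]$, and satisfies $\int_0^Th\,d\tau=h_1$.
\end{proposition}

\begin{proof}
For a stack $M$, define
\[
\beta=\frac{\max_Mw+\min_Mw}{\max_Mw-\min_Mw},\qquad F=\Big(\frac{a_1}{\kappa},\dots,\frac{a_{m-1}}{\kappa},\beta\Big)\in\R^m .
\]
Since $M$ is connected, it intersects $\Sigma$ if and only if $|\beta|\leq1$. Given parameters $\mathbf p\in[-1,1]^m$, we run the flow until the first time $T(\mathbf p)\geq0$ at which $\max_i|F_i|\geq1$ or $\int_0^\tau h=h_1$.

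First, we show that the flow is controlled up to and slightly beyond this time. Consider any interval on which the flow is controlled and has not been stopped. By \eqref{eq:hgrowth}, we have $h(\tau)\leq2e^\mu\int_0^\tau h$ for $\tau\geq1$ and $h(\tau)\leq2e^\mu h(0)$ for $\tau\leq1$. So $h\leq\frac12h_0$ when $\eps_0$ is small. By \eqref{eq:initiala} and the stopping rule, $|a_j|<3\kappa$. Hence, \eqref{eq:epsh}, \eqref{eq:outer} and Proposition \ref{prop:neck} show that all the inequalities defining a controlled flow hold with room to spare.

By Lemma \ref{lem:necksize}, the curvature is bounded on this interval. So the flow extends smoothly past its endpoint, remains embedded, and remains controlled for a short time. Moreover, $h\geq C^{-1}g$ grows exponentially by Lemma \ref{lem:gap}. Therefore $T(\mathbf p)$ is finite, and the claim follows. By continuous dependence on the initial data, the flows for nearby parameters are also controlled on a common interval that extends beyond $T(\mathbf p)$.

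Second, we show that $T$ is continuous. It is lower semicontinuous by its definition. For upper semicontinuity, it suffices to check that each stopping inequality becomes strict immediately after it is attained. If $|a_j|=\kappa$, then $\frac{d}{d\tau}|a_j|>0$ by Proposition \ref{prop:neck}(c). If $|\beta|=1$, then $M_\tau$ lies on one side of $\Sigma$. By the strong maximum principle, it is disjoint from $\Sigma$ at later times, so $|\beta|>1$. The integral of $h$ is strictly increasing.

Thus, $\Phi(\mathbf p):=F(M_{T(\mathbf p)})$ is a continuous map from $[-1,1]^m$ to $\R^m$. On the face $\alpha_j=\pm1$, \eqref{eq:initiala} gives $T=0$ and $\pm\Phi_j>1$. On the face $b=\pm1$, the initial hypersurface lies in $\{\pm w>0\}$, so $T=0$ and $\pm\Phi_m>1$. By the Poincar\'e-Miranda theorem, $\Phi$ has a zero. The corresponding flow is stopped by the integral condition, and it satisfies $|\beta|<1$ throughout.
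\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:shoot} along a sequence $\eps_0\to0$. Since $h(0)\to0$, \eqref{eq:hgrowth} shows that $T\to\infty$. Translate time so that the flows are defined on $[-T,0]$. By Lemmas \ref{lem:gap} and \ref{lem:ratio},
\begin{equation}\label{eq:decay}
h(\tau)\leq Cg(\tau)\leq Ce^{(\mu-\eta)\tau}g(0)\leq Ce^{(\mu-\eta)\tau}h(0).
\end{equation}
Integrating gives $h(0)\geq C^{-1}h_1$. Then \eqref{eq:hgrowth} and Lemma \ref{lem:ratio} give a positive lower bound for $g(\tau)$ at each fixed $\tau\leq0$, uniformly along the sequence.

By \eqref{eq:outer}, we may assume that the functions $u_k$ converge locally smoothly on $\Sigma_2\times(-\infty,0]$, where $\Sigma_2$ is $\Sigma$ minus the two disks of radius $r_1/2$. By the strong maximum principle, each limiting gap $u_{j+1}-u_j$ is either positive for all times, or identically zero for all sufficiently negative times. The lower bound for $g$ shows that at least one gap is positive. We claim that all of them are.

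Otherwise, a positive gap is adjacent to a vanishing gap. The two arrangements are symmetric, so suppose that the $j$th gap is positive and that $u_{j+1}\equiv u_{j+2}$ in the limit at some time $\tau$. Near the pole $Q_j$, the sheet $S_{j+1}$ is the upper end of $N_j$. Near the same pole, $S_{j+2}$ is either the lower end of $N_{j+2}$, or a graph without a neck. In the second case, set $\eps_{j+2}=0$.

Along a subsequence, $\max(\eps_j,\eps_{j+2})(\tau)$ converges to some $e\leq Ch_0$. By Lemma \ref{lem:necksize}, $e>0$. By \eqref{eq:epspast}, the two sheets are ordered graphs over $\{7Re<\rho<r/2\}$ for a short time before $\tau$. So their limits coincide on this annulus at time $\tau$, by the strong maximum principle. However, (S2) and \eqref{eq:outer} show that at $\rho=8Re$ their radial derivatives differ by at least
\[
f'(8R)-C(\Sigma,m)\big(\sqrt e+r^3\big).
\]
Indeed, the catenoidal part of $S_{j+1}$ increases with $\rho$, that of $S_{j+2}$ decreases, and the larger neck contributes slope $f'(8R)$. This quantity is positive for small $r$, which proves the claim.

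By Lemma \ref{lem:necksize}, all the $\eps_j$ are now bounded below on compact time intervals, uniformly along the sequence. So the curvature is bounded on such intervals. A subsequence converges smoothly to a rescaled flow $M_\tau$, $\tau\leq0$, of immersions of the connected sum of $m$ copies of $\Sigma$.

Each of these immersions is a smooth limit of embeddings, so its local sheets do not cross. By the strong maximum principle, the set of its multiple points is open. This set is also closed, and it misses the points over $\Sigma_2$. Since the domain is connected, the set is empty. Hence, $M_\tau$ is embedded.

By \eqref{eq:epsh} and \eqref{eq:decay}, the limit satisfies $h(\tau)+\eps_j(\tau)\leq Ce^{(\mu-\eta)\tau}$. Thus, as $\tau\to-\infty$, each of the $m$ sheets converges smoothly to $\Sigma$ away from the poles. By (S2), the area of a neck in $\{\rho\leq\varrho\}$ is at most $C\varrho^n$ for $\varrho\geq\eps_j$. Hence, $M_\tau$ converges as a varifold to $\Sigma$ with multiplicity $m$.

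Finally, we undo the rescaling. The family $\sqrt{-t}\,M_{-\log(-t)}$, $t\leq-1$, is a mean curvature flow that satisfies (1) and (2). By Huisken's monotonicity formula, each of its Gaussian areas is at most the limit at $-\infty$ with the same spacetime center. That limit is $m$ times the Gaussian area of $\Sigma$, which equals $m\lambda(\Sigma)$ by \cite[Lemma 7.10]{CM-generic}. The value is approached as $t\to-\infty$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:sphere} and \ref{cor:cylinder}]
On the shrinking sphere, $|A|^2=\frac12$, so $\mu=1$. Apply Theorem \ref{thm:main} with $\eta=\frac14$. The time slices are spheres, and they lie within distance $C(-t)^{-1/4}$ of $S^n(\sqrt{-2nt})$. The top sheet covers the sphere outside a disk of radius at most $C(-t)^{-1/4}$, by \eqref{eq:epsh} and \eqref{eq:ends}, so the Hausdorff distance tends to zero. The necks make the time slices nonconvex. For Corollary \ref{cor:cylinder}, take the product of the $k$-dimensional solution with $\R^{n-k}$.
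\end{proof}

\end{document}
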